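# Haken hyperbolic 3-manifolds without pseudo-Anosov flows & a criterion for fillings of punctured torus bundles

Claude

*Autonomous unpublished manuscript*

**Abstract.** A pseudo-Anosov flow on a closed hyperbolic 3-manifold yields an essential lamination, and makes the fundamental group act on the circle with two invariant laminations. Gabai and Mosher constructed such a flow whenever the manifold contains a non-separating surface. We show that an incompressible surface is not enough: there are closed hyperbolic Haken 3-manifolds with no pseudo-Anosov flow. Among closed hyperbolic 3-manifolds with no such flow, infinitely many have genuine laminations, and infinitely many have taut, non-co-orientable foliations. The examples come from an arithmetic criterion which decides, for every hyperbolic Dehn filling of every hyperbolic once-punctured torus bundle, whether it carries a pseudo-Anosov flow.

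## 1. Introduction

### 1.1. Background and Motivation

Baik and Kim [BK] characterize Fuchsian groups by their invariant circle laminations, and ask how far the picture extends to Kleinian groups. The existence half of their theorem builds the laminations out of essential curves. It applies to every hyperbolic 2-orbifold except the geometric pairs of pants.

In dimension three, pairs of invariant laminations are tied to flows. A pseudo-Anosov flow gives a faithful circle action preserving two laminations [CD]. Conversely, suitable invariant pairs of laminations give pseudo-Anosov flows [FL, CL]. A three-dimensional existence theorem would therefore build a flow out of an essential surface. Gabai and Mosher [Mo2] do this when the first Betti number is positive.

The known closed hyperbolic manifolds without pseudo-Anosov flows fail a weaker condition. The group of the Weeks manifold has no faithful circle action [CD]. Fenley's examples [Fe2], which build on Roberts–Shareshian–Stein [RSS], have no essential lamination. To our knowledge, the following question was open.

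**Question 1.1.** *Does every closed hyperbolic 3-manifold which is Haken, or more generally contains an essential lamination, carry a pseudo-Anosov flow?*

Throughout, Anosov flows count as pseudo-Anosov.

### 1.2. Main results

The answer is negative.

**Theorem A.** *Each of the following classes contains closed orientable hyperbolic 3-manifolds with no pseudo-Anosov flow:*

1. *Haken manifolds;*
2. *manifolds with a genuine essential lamination;*
3. *manifolds with a taut, non-co-orientable foliation.*

*There are infinitely many examples in (2) and (3), and those in (2) have unbounded volume.*

For (1) we give two examples, which are free quotients of the 6-fold and 10-fold cyclic branched covers of the figure-eight knot. We do not know whether there are infinitely many Haken examples. Theorem A and the main theorems of [FL] and [CL] give the following.

**Corollary 1.2.** *These manifolds have no quasigeodesic flow. Their groups have no uniform quasimorphism and no equivariant CaTherine wheel $S^1\to\partial\mathbb H^3$.*

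To state the criterion behind Theorem A, let $f\in SL_2(\mathbb Z)$ with $|\operatorname{tr}f|>2$, and put
$$\Sigma=(\mathbb R^2\setminus\mathbb Z^2)/\mathbb Z^2,\qquad N_f=\Sigma\times\mathbb R/(x,z)\sim(fx,z+1).$$
Consider a slope $r$ which winds $q\ge1$ times around the base circle. Its lift to $(\text{circle of directions})\times\mathbb R$ joins an eigendirection $\theta$ of $f$ at level $0$ to $f^q\theta=\pm\theta$ at level $q$. It turns through an angle $\varepsilon\pi$ with $\varepsilon\in\mathbb Z$. Write $M_f(q,\varepsilon)$ for the filling along $r$. Every hyperbolic filling of $N_f$ has this form, and $|\varepsilon|$ is the intersection number of $r$ with the degeneracy locus.

A *minimal path* is an edge path $(v_i)_{i\in\mathbb Z}$ in the Farey graph such that $fv_i=v_{i+m}$ for some $m\geq 1$, and $v_{i-1},v_{i+1}$ are never equal or adjacent. There are finitely many, and they are easy to list (§2.1). The eigenlines of $f$ cut $\mathbb{RP}^1$ into an arc which $f$ moves positively and an arc which it moves negatively. Let $m_+$ and $m_-$ count the slopes $v_1,\dots,v_m$ in these two arcs.

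**Theorem B.** *Suppose that $M_f(q,\varepsilon)$ is hyperbolic. It carries a pseudo-Anosov flow if and only if $|\varepsilon|\ge2$, or some minimal path satisfies*
$$qm>4\quad\text{and}\quad \frac{qm-4}{q(m_+-m_-)+2\varepsilon}\ \text{ is an odd integer.}\tag{$*$}$$

The case $|\varepsilon|\geq2$ is Fried's surgery on the suspension flow [Fr]. The flows given by $(*)$ are surgeries on billiard flows of right-angled polygons. Tsang [Ts] studied closely related flows on Montesinos link complements. The main content of Theorem B is that no other filling has a flow. The closest earlier classification is Yu's [Yu], for Anosov flows on surgeries on the figure-eight knot.

The proof of necessity has two steps. First, we show that every nontrivial action on a tree comes from a minimal path. Minimal paths were introduced by Floyd and Hatcher [FH] to classify incompressible surfaces; see also [CJR, Se]. Our trees carry no invariant metric, and we use a form of Rauzy induction in place of a complexity count. Second, we show that the forward direction of a flow forces $(*)$. This step is modelled on the theorems of Ghys [Gh] and Barbot [Bar] on Anosov flows in Seifert manifolds.

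### 1.3. Organization

Section 2 attaches a Seifert orbifold to each minimal path and recalls facts about flows. Section 3 treats actions on trees. Section 4 proves necessity in Theorem B. Section 5 proves sufficiency and deduces Theorem A.

## 2. Basic notions and notations

Throughout, $M=M_f(q,\varepsilon)$ is hyperbolic, $\Gamma=\pi_1M$, and $K$ is the core of the filling. Put $G=\pi_1N_f$ and $F=\pi_1\Sigma$. The image of $F$ has finite index in $\Gamma$. In particular it is not cyclic, so primitive elements of $F$ have infinite order in $\Gamma$.

### 2.1. Slopes and minimal paths

The integer $\varepsilon$ is even if $\operatorname{tr}f>0$, and $\varepsilon\equiv q \pmod 2$ if $\operatorname{tr}f<0$. So the slopes with $|\varepsilon|\le1$ are $(1,0)$ in the first case, and $(2,0)$ and $(q,\pm1)$ with $q$ odd in the second.

**Lemma 2.1.** *If $|\varepsilon|\le1$, then $M$ has no co-orientable taut foliation.*

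*Proof.* The fillings with $q=1$ and $|\varepsilon|\le1$ are L-spaces [Bal, Theorem 4.1]. For negative trace, the remaining slopes are iterated Farey sums of $(1,1)$ and $(1,-1)$. The order $|H_1|=q\,|2-\operatorname{tr}f|$ is additive under these sums, so those fillings are L-spaces too [OS2, Proposition 2.1]. An L-space has no co-orientable taut foliation [OS1, Bo, KR]. ∎

Along a minimal path, $v_{i+1}$ is obtained from $v_{i-1}$ by $a_i$ Dehn twists about $v_i$, where $|a_i|\ge2$. No edge path with this property closes up, since a triangulated polygon has two ears.

We recall the list of minimal paths [FH]. Conjugate $f$ to $\pm\mathsf L^{b_1}\mathsf R^{b_2}\cdots\mathsf R^{b_{2n}}$, where $\mathsf L,\mathsf R$ are the two positive elementary matrices and $b_j\ge1$. The Farey triangles crossed by the axis of $f$ form fans of $b_j$ triangles, whose pivots lie alternately on the two sides of the axis. A minimal path advances along this strip, visiting some pivots and skipping the others.

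The possible sets of skipped pivots are the subsets of $\mathbb Z/2n$ such that no two elements are consecutive, and each $j$ with $b_j=1$ is skipped or has a skipped neighbour. A skipped pivot is replaced by $b_j-1$ vertices on the opposite side, each with $|a|=2$. At a visited pivot, $|a|$ equals $b_j$ plus the number of skipped neighbours.

### 2.2. The Seifert orbifold of a minimal path

Fix a minimal path, and rescale $z$ so that the period of $N_f$ is $m$. Let $\sigma_i\subset\Sigma\times\{i\}$ be the simple closed curve of slope $v_i$. These curves form a link $\sigma\subset M$ with $m$ components. Let $B$ be the disc with a cone point of order $q$ at its centre, bounded by $m$ mirrors meeting at right angles. Thus $\chi(B)=1/q-m/4$.

**Lemma 2.2.** *There is a Seifert orbifold $Y\to B$ whose singular set $S$ consists of one circle over each mirror, and a homeomorphism $M\setminus\sigma\cong Y\setminus S$ taking $K$ to the central fibre, with the following properties.*

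1. *The meridian of $\sigma_i$ has intersection number $|a_i|$ with the horizontal longitude, that is, the longitude cut out by a surface transverse to the fibres.*
2. *The Euler number is $e(Y)=\dfrac{m_+-m_-}{4}+\dfrac{\varepsilon}{2q}$.*

*Proof.* Cutting along $\Sigma\times\{i\}$ and regluing by twists about $\sigma_i$ does not change the complement of $\sigma$. Undo the $a_i$ twists in this way. Then $\sigma_i$ becomes $\{x=\frac12\}\times\{i\}$ for even $i$ and $\{y=\frac12\}\times\{i\}$ for odd $i$, and the monodromy becomes a rotation of the square torus. The old and new meridians of $\sigma_i$ meet $|a_i|$ times.

Cut along $\{x=\frac12\}\cup\{y=\frac12\}$ to obtain a solid torus $U$ with core $K$. Its boundary is covered by a cylinder with coordinates $(u,z)\in\mathbb R/\mathbb Z\times\mathbb R$, where the midpoints of the four sides of the square lie at $u\in\frac14\mathbb Z$. The deck transformation is
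$$\tau(u,z)=(u+c,z+m),\qquad c\in\tfrac m4+\tfrac12\mathbb Z .$$
Put $\rho_i(u)=i/2-u$. The curve $\sigma_i$ appears as two horizontal slits at level $i$, centred at the fixed points of $\rho_i$. The two copies of the rectangle between $\sigma_{i-1}$ and $\sigma_{i+1}$ are glued by $\rho_i$.

Define $Y$ from $U$ by folding each circle $\{z=\text{const}\}$ of $\partial U$ by $\rho_i$ whenever $|z-i|\le\frac12$. Its singular set is the image of the vertical segments fixed by these folds.

Now shrink the slits in the first description, and the vertical segments in the second, to points, and delete these points. Both descriptions give the same tiling of $\partial U$ by ideal quadrilaterals, with the same face pairings. Hence $M\setminus\sigma\cong Y\setminus S$. The new meridian of $\sigma_i$ crosses only the faces above and below its ideal vertices. In $Y$ it runs up one vertical segment and down the other, so it is the horizontal longitude. This proves (1).

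The folds preserve the vertical direction, so $q\,e(Y)$ is the total change of $u$ along $r$. Lift the slopes $v_i$ to angles in the interval of length $\pi$ between two consecutive repelling eigendirections. The step from $v_i$ to $v_{i+1}$ is then positive exactly when $v_i$ lies in the positive arc, and it changes $u$ by $\pm\frac14$. So an eigendirection drifts in the coordinate $u$ by $(m_+-m_-)/4$ per period. In $q$ periods, $r$ gains $\varepsilon/2$ turns on an eigendirection. This proves (2). ∎

A *horizontal foliation* of $Y$ is a foliation transverse to the fibres. Its leaves are tiled by $qm$-gons, four around each vertex, with one tile for each intersection with $K$. In $Y\setminus S$, exactly one annular end of a leaf runs into each circle of $S$, and it has the horizontal slope. By Lemma 2.2(1), the foliation extends to a singular foliation $\mathcal G$ of $M$. It has $|a_i|$ prongs along $\sigma_i$, and $\sigma_i$ rotates them by one step.

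Splitting open the leaves through $\sigma$ gives a lamination $\Lambda$.

**Lemma 2.3.** *If no leaf of $\Lambda$ is a sphere or a torus bounding a solid torus, then $\Lambda$ is essential. The hypothesis holds if $qm>4$.*

*Proof.* A complementary region is a union of solid tori around some of the $\sigma_i$ and $I$-bundles over the split leaves. They are glued along annuli which wind $|a_i|\ge2$ times around the solid tori. No base surface is a disc, because $\sigma_i$ has infinite order. So the region is irreducible, and its boundary is incompressible and end-incompressible. These are the remaining conditions in the definition of [GO]. Finally, a closed leaf made of $n$ tiles has Euler characteristic $n(1-qm/4)$. ∎

The leaves of an essential lamination are $\pi_1$-injective and lift to properly embedded planes [GO].

### 2.3. Trees and pseudo-Anosov flows

A *tree* $T$ is a Hausdorff $\mathbb R$-order tree. Any two points are joined by a unique arc $[p,p']$, and actions preserve arcs. We write $\hat T$ for $T$ together with its ends. A *direction* at $t$ is a component of $T\setminus\{t\}$, and a *turn* at $t$ is a pair of distinct directions. Every automorphism fixes a point of $\hat T$.

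Let $\phi$ be a pseudo-Anosov flow on $M$. A *sheet* is a nonsingular stable leaf in $\tilde M$, or a component of a singular stable leaf minus its singular orbit. A *face* of a leaf is the frontier of one of its complementary regions, together with that choice of side. We use the following standard facts [Mo1, FM, Fe1, BM].

* The translates of every sheet are dense, since flows on atoroidal manifolds are transitive.
* Faces are properly embedded planes, uniformly contractible and uniformly Gromov hyperbolic. The orbits in a face are uniform quasigeodesics, and are all forward asymptotic.
* The stabilizer of a leaf is trivial, or is cyclic and translates along an orbit in the leaf.
* Two non-separated leaves are invariant under a common nontrivial element.

Identifying non-separated stable leaves gives a tree $T_\phi$; compare [RSS]. Compact subsets of $\tilde M$ map into finite subtrees. Maximal cyclic subgroups of $\Gamma$ are malnormal, so by the last two facts the point stabilizers of $T_\phi$ are cyclic or trivial.

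Call a turn *legal* if it consists of the two sides of a sheet. Since $\tilde M$ is simply connected, the leaves over $t$ and the directions at $t$ form a bipartite tree under adjacency. In particular a legal turn determines its sheet. A compact arc of $T_\phi$ is covered by the images of finitely many unstable segments, so it makes only finitely many illegal turns.

## 3. Actions on trees come from minimal paths

**Theorem 3.1.** *Let $|\varepsilon|\le1$. Suppose that $\Gamma$ acts on a tree $T$, that $\Gamma$ fixes no end, and that $F$ fixes no point of $T$. Then there are a minimal path, a horizontal foliation of its orbifold $Y$, and an equivariant map $\pi:\tilde M\to T$ which is constant on the leaves of $\tilde{\mathcal G}$ and maps each lift of $K$ homeomorphically onto an open arc.*

Identify $\tilde\Sigma$ with $\mathbb H^2$. The group $G$ acts on $\partial\mathbb H^2$, and $F$ is transitive on the cusps. The stabilizer of a cusp has cyclic image in $\Gamma$, so it fixes a point of $\hat T$. This gives a $G$-equivariant map $\omega$ from the set of cusps to $\hat T$.

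We record one consequence of the hypotheses:
$$F\text{ fixes no point of an arc }[\omega(c),\omega(c')].\tag{3.1}$$
Indeed, such a point would be an end, hence equal to $\omega(c)$ or $\omega(c')$. Then $\omega$ would be constant and $\Gamma$ would fix an end.

### 3.1. Lines

A *half-tree* is a nonempty proper subset $h\subset\hat T$ such that $h$ and its complement are convex. It colours each cusp $c$ according to whether $\omega(c)\in h$.

A Farey triangle determines an $F$-invariant ideal triangulation $\Delta$ of $\mathbb H^2$. In each triangle with two colours, draw the arc cutting off the odd corner. These arcs join up to form disjoint bi-infinite curves, the *$h$-lines*. Each edge meets at most one $h$-line. A line has equal endpoints in $\partial\mathbb H^2$ only if it circles a single cusp.

Let $\mathcal L(\Delta)$ be the set of pairs $(h,\ell)$, where $\ell$ is the geodesic joining the distinct endpoints of an $h$-line. No two of these geodesics cross. If they did, two half-trees would colour cusps in all four possible ways, which cannot happen in a tree.

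A Farey edge determines a tiling of $\mathbb H^2$ by the $F$-translates of an ideal square $Q=c_1c_2c_3c_4$. Put $\omega_i=\omega(c_i)$. Call the edge a *saddle* if $[\omega_1,\omega_3]$ and $[\omega_2,\omega_4]$ are disjoint. If it is not a saddle, no half-tree colours the corners alternately, so exchanging the diagonals does not change $\mathcal L$.

**Lemma 3.2.** *Some Farey edge crossing the axis of $f$ is a saddle.*

*Proof.* Suppose not. All triangulations along the axis then have the same set $\mathcal L$, which is therefore $G$-invariant. By (3.1), some two adjacent triangles have different medians in $\hat T$. A half-tree separating these medians gives a line which turns both left and right. So there is a pair $(h,\ell)\in\mathcal L$.

We use the two invariant geodesic laminations of $f$ [CB]. Each is minimal, and its complement in $\Sigma$ is a punctured bigon. If $\ell$ crosses one of them, its iterates accumulate on the other. If not, $\ell$ has an end asymptotic to a leaf. In both cases the closure of $G\ell$ contains one of the two laminations.

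Let $(\beta_j)_{j\in\mathbb Z}$ be the boundary leaves of this lamination around the cusp fixed by the filling slope $r\in G$. Then $r\beta_0=\beta_{\pm\varepsilon}$ equals $\beta_0$ or shares with it an endpoint which is not a cusp. So some edge of $\Delta$ crosses both $\beta_0$ and $r\beta_0$.

Choose $(h_n,\ell_n)\in\mathcal L$ with $\ell_n\to\beta_0$ and $\ell_n\ne\beta_0$. For large $n$ we have $r\ell_n\ne\ell_n$. This is clear if $\varepsilon=\pm1$. If $\varepsilon=0$, it holds because the endpoints of $\beta_0$ are isolated fixed points of $r$. But $r$ acts trivially on $T$, so $\ell_n$ and $r\ell_n$ come from two different $h_n$-lines through the same edge. This is a contradiction. ∎

### 3.2. States

The *core* of a square $Q$ is $I(Q)=\bigcap_i[\omega_i,\omega_{i+1}]$. For a saddle, it is the bridge from $[\omega_1,\omega_3]$ to $[\omega_2,\omega_4]$.

A *state* $(Q,p)$ is a choice of a *centre* $p\in I(Q)$, extended $F$-equivariantly to all squares of the tiling. Its $h$-lines are obtained by cutting off, in each square, every corner whose colour differs from that of the centre. This defines $\mathcal L(Q,p)$. The two ends of the core of a saddle give the sets $\mathcal L$ of the two adjacent triangulations.

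The centre of the square across the side $c_ic_{i+1}$ also lies on $[\omega_i,\omega_{i+1}]$. The side is *neutral* if this centre equals $p$. Otherwise it *leans* to $c_i$ or to $c_{i+1}$, according to which side of $p$ that centre lies on.

Applying the side pairings shows that opposite sides are both neutral or lean to opposite corners. By (3.1), not all sides are neutral. So there are two kinds of states.

* In a *cyclic* state, all non-neutral sides lean in the same rotational sense.
* In a *folded* state, after relabelling, two sides lean to $c_2$ and two lean to $c_4$. We say that it is folded *about the diagonal* $c_1c_3$.

As $p$ moves along the core towards $[\omega_2,\omega_4]$, the neighbouring centres move the opposite way. Thus the core consists of three consecutive intervals, some possibly empty: states folded about $c_1c_3$, cyclic states, and states folded about $c_2c_4$. Being folded is an open condition. Each pair of opposite sides is neutral at no more than one point, which is an end of the cyclic interval.

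For a slope $v$, a *$v$-strip* is a component of $\mathbb H^2$ minus the lifts of the ideal arc of slope $v$. Consider a state with a neutral pair of sides, and let $v$ be the slope of the other pair. All squares in a $v$-strip $P$ then have the same centre $p_P$. We call $(v,(p_P))$ a *wall*.

**Lemma 3.3.** *In a cyclic state, the centres of the squares around a cusp are arranged monotonically along an arc. The set $\mathcal L$ consists of the pairs $(h,s)$, where $s$ is a side of the tiling and $h$ separates the centres of the two squares adjacent to $s$. Two cyclic states have the same set $\mathcal L$ if and only if they are equal or define the same wall.*

*Proof.* The first assertion follows from the definition. Orient the squares so that every non-neutral side leans to its forward corner. Suppose that an $h$-line enters a square and cuts off the forward corner $c$ of the side through which it entered. The next centre is no closer to $\omega(c)$, so the line cuts off $c$ again. By induction it spirals around $c$ forever.

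A line therefore changes cusp at most once. It does so at the side $s$ exactly when $h$ separates the two adjacent centres, and it then has the endpoints of $s$.

Consequently $\mathcal L$ determines the non-neutral sides, and the arc between the centres adjacent to each. Around a cusp these arcs are consecutive, so they determine the centres. ∎

Now let $(Q,p)$ be folded about $c_1c_3$, and let $w$ be the slope of this diagonal. Let $g\in F$ generate the stabilizer of the $w$-strip containing the triangle $c_1c_2c_3$, with $gc_1=c_3$. Let $Q_j$ be the square with diagonal $c_1c_3$ and corner $g^jc_2$. Write $p'$ and $p''=g^{-1}p'$ for the centres across $c_2c_3$ and $c_1c_2$. Call the state *periodic* if $g$ fixes a point of $[p,p']\cap[p,p'']$. Cyclic states count as non-periodic.

**Lemma 3.4.** *Let $(Q,p)$ be folded as above.*

1. *If it is periodic, some half-tree $h$ contains all the points $g^jp$ and $g^j\omega_1$, and none of the points $g^jp'$ and $g^j\omega_2$. In particular $\mathcal L(Q,p)$ contains the axis of $g$.*
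2. *Otherwise $g$ translates an open arc containing $p$ and $p'$. If it translates from $p$ towards $p'$, then $(Q_{-1},p)$ is a state with the same set $\mathcal L$. In the opposite case this holds for $(Q_1,p)$. Repeating the move leads to a cyclic state.*

*Proof.* (1) The fixed point $o$ lies on every arc $[g^j\omega_1,g^j\omega_2]$. If $o\ne p$, the direction at $o$ towards $p$ contains $\omega_1$ and $g\omega_1$. It is therefore $g$-invariant, and we take it as $h$. If $o=p$, the direction towards $p'$ contains $\omega_2$ and $g\omega_2$, and we take its complement.

(2) The element $g$ maps $[p,p'']$ onto $[gp,p']$. Since the state is folded, each of these arcs contains $[p,p']$ or is contained in it. If one contains it and the other is contained in it, then $g$ has a fixed point in the smallest of the three arcs, and the state is periodic.

So, after exchanging $c_1$ and $c_3$ if necessary, both arcs are properly contained in $[p,p']$. As $g$ has no fixed point in $[p,p'']$, it translates the open arc $\bigcup_j g^j[p,gp]$, and this arc contains $p'$.

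Put $c_2^-=g^{-1}c_2$. The arc $[\omega_1,\omega(c_2^-)]=g^{-1}[\omega_3,\omega_2]$ passes through $g^{-1}p$, $p$, $p''$ in this order. Hence all four arcs from $\{\omega_1,\omega_3\}$ to $\{\omega_2,\omega(c_2^-)\}$ run through $[p,p'']$. It follows that $(Q_{-1},p)$ is a state.

The two states differ by exchanging the diagonals of the quadrilateral $c_1c_3c_2c_2^-$ and its translates. If $h$ separates $p$ from $p''$, both states have a single arc in this quadrilateral, from the side $c_1c_2^-$ to the side $c_3c_2$. Otherwise both cut off exactly the corners whose colour differs from that of $p$. So $\mathcal L$ is unchanged.

The new neighbouring centres are $g^{-1}p'$ and $g^{-2}p'$. The state remains folded about $c_1c_3$ until the sequence $g^{-j}p'$ reaches or passes $p$, and it is then cyclic. ∎

Call two non-periodic states *linked* if they are joined by a chain in which consecutive states either have the same set $\mathcal L$, or are both cyclic and belong to the same Farey edge.

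**Lemma 3.5.** *All non-periodic states of a given Farey edge are linked.*

*Proof.* Let $(Q,p)$ be folded and non-periodic, and suppose that the move leads to $Q_{-1}$. Let $p^+$ be further along the core, in the closure of the same folded interval. It suffices to link $(Q,p)$ and $(Q,p^+)$.

As the centre advances from $p$ to $p^+$, the arc $[p,p']$ shrinks, so it stays inside the arc translated by $g$. The same move therefore applies at $p^+$. This includes the limiting case $p=p''$, by the same argument. Both states become states on $Q_{-1}$ which are cyclic or folded about $c_1c_3$. We conclude by induction on the number of moves needed to make $(Q,p)$ cyclic. ∎

**Lemma 3.6.** *Every saddle crossing the axis of $f$ has non-periodic states, and the non-periodic states of all these saddles are linked.*

*Proof.* Take two consecutive saddles along the axis. The last state of the first and the first state of the second have the same set $\mathcal L$. By Lemmas 3.3 and 3.4, a state is periodic exactly when $\mathcal L$ contains the axis of a hyperbolic element. So either both states are non-periodic, and hence linked, or both are periodic.

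Suppose that both are periodic. Lines do not cross, so the two states are folded about diagonals of the same slope $w$. Thus $w$ is the diagonal created by the first saddle and removed by the second. It follows that the two ends of the core of a saddle are never periodic about the same diagonal. Every saddle on the axis therefore has non-periodic states.

In the notation of Lemma 3.4, the two saddles have squares $Q_0$ and $Q_j$. The states of $Q_0$ which are periodic about $c_1c_3$ form an initial interval of its core. Let $p^*$ be the supremum of this interval. By compactness, $g$ fixes a point of $[p,p']\cap[p,p'']$ when $p=p^*$. The state at $p^*$ is still folded. Otherwise $p^*$ would be fixed by $g$ and by a side pairing, and these generate $F$. So $p^*$ is periodic, and it is not the far end of the core.

By Lemma 3.4(1), all the points $g^i\omega_2$ lie in one direction at $p^*$. Applying the same statement on the other side of $c_1c_3$, the fourth corners of all the $Q_i$ map into this direction as well. Hence, for $p$ slightly beyond $p^*$ and all $i$ between $0$ and $j$, the pair $(Q_i,p)$ is a state folded about $c_1c_3$.

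Since $(Q_0,p)$ is not periodic, $g$ translates an arc containing $p$ and all the points $g^ip'$. So none of these states is periodic, and consecutive ones differ by the move of Lemma 3.4(2). This links the two saddles. Lemma 3.5 finishes the proof. ∎

### 3.3. Proof of Theorem 3.1

Lemmas 3.2 and 3.6 give an $f$-invariant class of linked states. Call a Farey edge *complete* if its core contains two walls, one of each slope.

Let $\mathcal W$ be the graph whose vertices are the walls in our class, and whose edges are the complete Farey edges joining them. By Lemma 3.3, cyclic states of different Farey edges can be linked only through walls. Since $f$ moves every Farey edge, $\mathcal W$ is nonempty and connected.

For a square $Q$ of a complete edge, let $J_Q$ be the interval of cyclic states. It joins the two wall points. If $Q$ and $Q'$ are adjacent, then $J_Q$ and $J_{Q'}$ meet in exactly one endpoint. The intervals $J_Q$ around a cusp $c$ form an open arc $A_c\subset T$. This arc is also the union of the arcs $[p_P,p_{P'}]$ over consecutive strips at $c$, for either wall of the edge. Hence $A_c$ is the same for all edges of $\mathcal W$.

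Consider a wall and one of its strips $P$, with stabilizer $\langle g\rangle$. A boundary edge $s$ of $P$ determines the direction $\delta(s)$ at $p_P$ towards the point of the adjacent strip. A square $Q\subset P$ of a complete edge has sides $s,s'$ on the two boundaries of $P$, and $\delta(s)=\delta(s')$ is the direction of $J_Q$. Moreover $\delta(gs)\ne\delta(s)$, because $J_Q\cap gJ_Q=\{p_P\}$.

If a second complete edge at this wall differs from the first by $a$ twists, then
$$\delta(s)=\delta(g^as')=\delta(g^as).$$
Hence $|a|\ge2$. It follows that $\mathcal W$ is a tree. Since $f$ has no periodic slope, it translates along an axis in $\mathcal W$. This axis is a minimal path.

We now define $\pi$ on the lifts of the torus $\partial U$ from Lemma 2.2, which correspond to the cusps $c$. A lifted fibre over the corner between mirrors $i$ and $i+1$ consists of quarter turns, indexed by the squares of $\{v_i,v_{i+1}\}$ at $c$. Map these quarter turns homeomorphically and equivariantly onto the intervals $J_Q$.

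A lifted fibre over mirror $i$ consists of half turns, indexed by the edges of slope $v_i$ at $c$. At both ends of the mirror, a given half turn maps onto the same arc $[p_P,p_{P'}]$. Interpolate equivariantly through homeomorphisms onto that arc. The resulting map respects the folds, and sends every lifted fibre homeomorphically onto $A_c$.

Since $r$ acts trivially on $A_c$, the level curves close up to meridians of $U$. Fill them with meridian discs. This defines the horizontal foliation and the map $\pi$. ∎

## 4. Pseudo-Anosov flows force the divisibility condition

Suppose that $|\varepsilon|\le1$ and that $M$ carries a pseudo-Anosov flow $\phi$. Put $T=T_\phi$.

**Lemma 4.1.** *The action on $T$ satisfies the hypotheses of Theorem 3.1.*

*Proof.* Point stabilizers are cyclic, so $F$ fixes no point. Suppose that $\Gamma$ fixes an end, and orient all arcs towards it. Along an unstable segment the orientation changes at most once. If it changed across some sheet, it would change across all the translates of that sheet, which are dense. So it never changes.

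A singular leaf has a sheet neither of whose sides faces the end, and the orientation would change there. Hence $\phi$ is Anosov and its stable foliation is co-oriented. This foliation is taut, contradicting Lemma 2.1. ∎

Take the path, the foliation $\mathcal G$ and the map $\pi$ given by Theorem 3.1. Every leaf of $\tilde{\mathcal G}$ is crossed by a lift of $K$, and no lift crosses it twice. This excludes spheres and tori bounding solid tori. So $\Lambda$ is essential by Lemma 2.3, and the faces of $\tilde{\mathcal G}$ are properly embedded planes.

A *piece* is a component of a leaf of $\tilde{\mathcal G}$ minus the lifts of $\sigma$. All transversals to a given piece map to the same turn of $T$.

### 4.1. Comparing the two foliations

**Lemma 4.2.** *The turn of every piece is legal. The sheets determined by the pieces of a face $X$ all lie in one stable face $L(X)$.*

*Proof.* Only finitely many points of $K$ have illegal turns. So a piece with an illegal turn projects to a finite union of tiles. Each $\sigma_i$ is adjacent to only one leaf end, so the closure of this union is a whole compact leaf of $\mathcal G$. Then $\Lambda$ has a closed incompressible leaf whose group fixes a point of $T$. This group is not cyclic, a contradiction.

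Two pieces of a face which meet along a lift of $\sigma_i$ have turns $\{\delta,g\delta\}$ and $\{g^{-1}\delta,\delta\}$. Here $g$ generates the stabilizer of that lift, and $g^{a_i}\delta=\delta$. Let $E$ be the stable leaf realizing the first turn. If $gE\ne E$, then $\delta,E,g\delta,gE,\dots$ is a closed path without backtracking in the bipartite tree of §2.3. So $gE=E$, and both sheets lie in the face of $E$ on the side $\delta$. ∎

One period of the arc $\pi(\tilde K)$ is now realized, with all its turns, by finitely many compact unstable segments. Use them to define an equivariant map $\psi$ from the lifts of $K$ to $\tilde M$, sending each point into the sheet of its piece.

By compactness, the centres of neighbouring tiles of $X$ have images a bounded distance apart in $L(X)$. Stable faces are uniformly contractible, so $\psi$ extends to continuous maps
$$\psi_X:X\to L(X).$$
There is a constant $C_0$, independent of $X$, such that $\psi_X$ moves points by at most $C_0$ and sends tiles to sets of diameter at most $C_0$ in $L(X)$.

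**Lemma 4.3.** *For every direction $\delta$ and every stable leaf $E$, each component of $\pi^{-1}(\delta)$ contains a point at distance more than $2C_0$ from $E$.*

*Proof.* The stable leaves meeting a closed ball of radius $2C_0$ map into a finite subtree $Z$ of $T$. If all translates of $Z$ met pairwise, their intersection would be a finite invariant subtree, by Helly's theorem for trees. This is impossible, as point stabilizers are cyclic. So there are two such balls which no stable leaf meets simultaneously. By cocompactness there is $C_1$ such that the $2C_0$-neighbourhood of a stable leaf never contains a closed ball of radius $C_1$.

Call a pair $(\delta,V)$ *thin* if $V$ is a component of $\pi^{-1}(\delta)$ containing no closed ball of radius $C_1$. We must show that there is no thin pair.

An increasing union of directions is a direction or all of $T$. Paths and closed balls are compact, so the union of a chain of thin pairs is a thin pair; the union of the directions cannot be $T$, since $\tilde M$ contains large balls. If a thin pair exists, Zorn's lemma gives a maximal one $(\delta,V)$.

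Leave $V$ along a path made of leafwise paths and arcs in lifts of $K$. The exit occurs along some lift $\tilde K$. Then $\tilde K\cap\pi^{-1}(\delta)$ is a proper ray of $\tilde K$, and it lies in $V$. Choose $g$ in the stabilizer of $\tilde K$ which enlarges this ray. Then $g\delta\supsetneq\delta$ and $gV\supset V$, contradicting maximality. ∎

**Lemma 4.4.** *Each map $\psi_X$ is onto, and the assignment $X\mapsto L(X)$ is injective.*

*Proof.* Put $L=L(X)$, and call a point *far* if its distance from $L$ exceeds $2C_0$. The geodesic homotopy from the inclusion of $X$ to $\psi_X$ is proper and avoids far points. So $X$ separates two far points exactly when $L$ separates them and $\psi_X$ has odd degree.

A lift of $K$ crossing $X$ has a ray on each side. Each ray lies in a component of $\pi^{-1}(\delta)$ for a direction $\delta$ at $\pi(X)$, and this component misses $X$. By Lemma 4.3, both sides of $X$ contain far points. So $\psi_X$ has odd degree and is onto.

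Suppose that $L(X')=L$ with $X'\ne X$. The faces $X$ and $X'$ point in the same direction of $T$, so they share no piece. Both separate the far points exactly as $L$ does, so the region between them contains no far point. But a lift of $K$ crossing $X$ into this region gives a component of some $\pi^{-1}(\delta)$ inside it. This contradicts Lemma 4.3. ∎

**Lemma 4.5.** *For the leaves $X$ which avoid the lifts of $\sigma$, the maps $\psi_X$ are quasi-isometries with uniform constants.*

*Proof.* The maps are uniformly coarsely Lipschitz and onto. So it suffices to exclude sequences of tile centres $x_n,x_n'\in X_n$ whose distance in $X_n$ tends to infinity, while their images stay a bounded distance apart in $L(X_n)$.

Such points stay a bounded distance apart in $\tilde M$. After translating and passing to a subsequence, they lie on two fixed lifts of $K$ and converge monotonically to points $x,x'$. Let $X,X'$ be the faces through $x,x'$ on the side of approach.

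The bounded leafwise paths between the images converge to a path in a stable face. Hence $L(X)=L(X')$, and $X=X'$ by Lemma 4.4. A path from $x$ to $x'$ in $X$ lifts to the nearby leaves $X_n$. A leaf meets each lift of $K$ at most once, so the lifted path joins $x_n$ to $x_n'$. Its length is bounded, a contradiction. ∎

### 4.2. The forward endpoint

Write the universal cover of $Y$ as $\tilde B\times A$, where $A\cong\mathbb R$ and the horizontal leaves are the sets $\tilde B\times\{t\}$. The singular set lifts to a locally finite family of lines, each contained in a leaf. Call $t$ *generic* if its leaf contains no such line.

For generic $t$, the leaf $\tilde B\times\{t\}$ is identified with a leaf of $\tilde{\mathcal G}$. By Lemma 4.5 it is uniformly quasi-isometric to a stable leaf. Thus $\tilde B$ is Gromov hyperbolic and unbounded, so
$$qm>4.$$
Let $\xi(t)\in\partial\tilde B$ correspond to the common forward endpoint of the orbits in that stable leaf. The map $\xi$ is $\pi_1Y$-equivariant.

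**Proposition 4.6.** *The map $\xi$ extends continuously to $A$.*

*Proof.* Fix $t\in A$ and a tile centre $x_0\in\tilde B$. Consider the component of $\tilde B\times\{t\}$ minus the singular lines which contains $x_0$. It is identified with a piece of $\tilde{\mathcal G}$, and $\psi$ sends its tile centres into a single sheet.

We claim that the piece contains tile centres $x_s\to\infty$ whose images lie within a bounded distance, in this sheet, of the forward orbit of $\psi(x_0)$.

If $t$ is generic, the piece is a whole leaf. By Lemma 4.4 the images of its tile centres are coarsely dense in a stable face. So the sheet is that whole face, and the claim follows.

Otherwise the piece is adjacent to a lift of some $\sigma_i$. It is preserved by a conjugate $g$ of $\sigma_i^{a_i}$. Then $g$ preserves the sheet and translates along an orbit in its closure. Replacing $g$ by $g^{-1}$, we may assume that it translates forwards. The points $x_s=g^sx_0$ satisfy the claim.

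Compact paths in the piece, and in the sheet, lift to nearby leaves on both sides. By Lemma 4.5 and the stability of quasigeodesics, there is therefore a constant $C$ with the following property. For every $s$, and every generic $t'$ close enough to $t$, the point $x_s$ lies within $C$ of the ray from $x_0$ to $\xi(t')$. Since $x_s\to\infty$, the points $\xi(t')$ converge as $t'\to t$. These limits define the extension. ∎

*Proof of necessity in Theorem B.* The map $(x,t)\mapsto(x,\xi(t))$ descends to a fibre-preserving map from $Y$ to the unit tangent bundle of $B$, covering the identity. Let $k$ be its degree on regular fibres. Euler numbers multiply by the fibre degree, so with a suitable orientation
$$k\,e(Y)=\frac m4-\frac1q .$$
Over a corner of $B$, the rotation of order two acts on the fibres of both bundles as a free involution. A map of circles which commutes with free involutions has odd degree. So $k$ is odd, and Lemma 2.2(2) gives $(*)$. ∎

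## 5. Flows and laminations from right-angled polygons

### 5.1. Sufficiency in Theorem B

Let $j$ be coprime to $q$, with $0<j<qm/4$. There is a regular right-angled hyperbolic $m$-gon with cone angle $2\pi j/q$ at its centre. It is made of $m$ triangles with angles $\frac{2\pi j}{qm},\frac\pi4,\frac\pi4$. Its holonomy is a representation of $\pi_1B$ in $\operatorname{Isom}(\mathbb H^2)$.

Let $Y_j\to B$ be the associated flat bundle with fibre $\partial\mathbb H^2$. It has a horizontal foliation. For $j=1$ it is the unit tangent bundle of $B$, and the foliation is the stable foliation of the geodesic flow.

**Lemma 5.1.** *Suppose that $q$ is odd or $q=2$, and that $k\,e(Y)=m/4-j/q$ with $k$ odd. Then $Y$ is a $|k|$-fold fibrewise cover of $Y_j$.*

*Proof.* Along the boundary of the polygon, identify the fibres of $Y_j$ with unit tangent circles. Let $2\pi u$ be the angle from a parallel frame, chosen so that side $i$ has direction $u=i/4$. Then $Y_j$ has the description in the proof of Lemma 2.2, with $c=m/4$. By Gauss–Bonnet, $u$ changes by $qm/4-j$ along the meridian.

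Since $k$ is odd, the map $u\mapsto ku$ commutes with every $\rho_i$. Along the meridian of $U\subset Y$, the coordinate $u$ changes by $q\,e(Y)=qc+b$, where $b$ is an integer coprime to $q$. The hypothesis gives
$$q\left(kc-\tfrac m4\right)=-j-kb,\qquad kc-\tfrac m4\in\tfrac12\mathbb Z.$$
Hence $kc-m/4$ is an integer. This is immediate if $q$ is odd. If $q=2$, it holds because $j,k,b$ are odd.

So $(u,z)\mapsto(ku,z)$ also commutes with the deck transformations. It takes meridians homeomorphically to meridians, and therefore extends to a covering of the solid tori. ∎

*Proof of sufficiency in Theorem B.* Fried surgery along closed orbits of a transitive flow gives a pseudo-Anosov flow, provided that each new meridian meets the stable half-leaves at least twice [Fr]. Orbits with one prong are allowed before the surgery. See [AT] for the passage from topological to smooth flows.

If $|\varepsilon|\ge2$, apply this to the suspension of $f$.

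Suppose that $|\varepsilon|\le1$ and that $(*)$ holds. By Lemma 5.1, $Y$ covers $Y_1$, and the geodesic flow lifts to $Y$. The singular circles lie over the vectors tangent to the mirrors, so they are closed orbits with one prong. The stable half-leaf of each has the horizontal slope. By Lemma 2.2(1), surgery along these orbits gives a flow on $M$ with $|a_i|\ge2$ prongs at $\sigma_i$. ∎

For example, $M_{(\mathsf{LR})^n}(1,0)$ is the $n$-fold cyclic branched cover of the figure-eight knot, which is hyperbolic for $n\ge4$ [HKM]. It has a minimal path with $(m_+,m_-)=(n-1,2)$, so it carries a pseudo-Anosov flow.

### 5.2. Proof of Theorem A

**Lemma 5.2.** *Let $q\ge3$ be odd and $\varepsilon=\pm1$. If a minimal path has $m_+\ne m_-$ and $\mu=\min(m_+,m_-)$ is odd, then $Y$ has a horizontal foliation.*

*Proof.* We have $e(Y)\ne0$ and $m/4-|e(Y)|=j/q$, where $j=(q\mu\pm1)/2$ is a positive integer coprime to $q$. Apply Lemma 5.1 with $k=\pm1$. ∎

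*Proof of Theorem A.* (1) Let $f=-(\mathsf{LR})^n$ with $n\in\{3,5\}$, and let $M=M_f(2,0)$. The homomorphism $G\to\mathbb Z/2$ given by the fibration kills the filling slope. The resulting double cover of $M$ is $M_{(\mathsf{LR})^{2n}}(1,0)$, so $M$ is hyperbolic.

Here every $b_j$ equals $1$, so the sets of skipped pivots are the maximal independent sets in a cycle of length $2n$. Condition $(*)$ requires $(m-2)/(m_+-m_-)$ to be an odd integer. Up to exchanging $m_+$ and $m_-$, the possibilities are as follows.

| $n$ | $(m_+,m_-)$ | $(m-2)/(m_+-m_-)$ |
|---|---|---|
| $3$ | $(3,0)$ | $1/3$ |
| $3$ | $(2,2)$ | undefined |
| $5$ | $(5,0)$ | $3/5$ |
| $5$ | $(4,2)$ | $2$ |
| $5$ | $(3,3)$ | undefined |

By Theorem B, neither manifold has a pseudo-Anosov flow.

For the paths $(2,2)$ and $(3,3)$ we have $e(Y)=0$, so the curves $\{u=\text{const}\}$ are meridians of $U$. They extend to a horizontal foliation. Its holonomy is generated by the maps $\rho_i$ and $u\mapsto u+c$, so it is finite and all leaves are compact. Since $qm>4$, Lemma 2.3 shows that a leaf avoiding $\sigma$ is a closed incompressible surface. Thus $M$ is Haken.

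(2) Let $f=-(\mathsf L^2\mathsf R^2)^n$ with $n\geq2$ even, and let $M=M_f(q,1)$ with $q>n+1$ odd. Every minimal path has $m=2n$ and $m_+-m_-=2l$ for some integer $l$. Condition $(*)$ would give an odd integer $k$ with
$$qn-2=k(ql+1).$$
By parity $l\ne0$. Hence $|k|\le(qn-2)/(q-1)<n+1$, and so $|k|\le n-1$. But $q$ divides the odd number $k+2$, whose absolute value is at most $n+1$. This is impossible, so $(*)$ fails.

By Thurston's Dehn surgery theorem, $M$ is hyperbolic for large $q$, and its volume tends to $n\cdot\operatorname{vol}(N_{\mathsf L^2\mathsf R^2})$ as $q\to\infty$. These manifolds have no pseudo-Anosov flow.

The path skipping a single pivot has $\{m_+,m_-\}=\{n+1,n-1\}$, and has vertices with $|a_i|=3$. Lemmas 5.2 and 2.3 give an essential lamination. It is genuine, because the complementary region containing a three-pronged curve is not an $I$-bundle.

(3) Let $f=-\mathsf L^2\mathsf R\mathsf L\mathsf R$, and let $M=M_f(q,1)$ with $q$ odd and large, so that $M$ is hyperbolic. There are three minimal paths, with $\{m_+,m_-\}$ equal to $\{3,0\}$, $\{2,0\}$ and $\{2,1\}$. The absolute values of the ratios in $(*)$ are
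$$\frac{3q-4}{3q\pm2},\qquad\frac{2q-4}{2q\pm2},\qquad\frac{3q-4}{q\pm2}.$$
The first two lie strictly between $0$ and $1$. The third is $3-\frac{10}{q+2}$ or $3+\frac2{q-2}$, which is not an integer for odd $q\ge5$. So $M$ has no pseudo-Anosov flow.

The third path has $|a_i|=2$ for all $i$. Hence the singular foliation $\mathcal G$ given by Lemma 5.2 is an ordinary foliation. It is taut because $K$ is a closed transversal meeting every leaf, and it is not co-orientable by Lemma 2.1. Finally, $|H_1(M)|=q\,|2-\operatorname{tr}f|$, so different values of $q$ give different manifolds. ∎

## References

[AT] I. Agol and C. C. Tsang, *Dynamics of veering triangulations: infinitesimal components of their flow graphs and applications*, arXiv:2201.02706.

[BK] H. Baik and K. Kim, *Characterization of Fuchsian groups as laminar groups & the structure theorem of hyperbolic 2-orbifolds*, arXiv:2110.06481.

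[Bal] J. Baldwin, *Heegaard Floer homology and genus one, one-boundary component open books*, J. Topol. 1 (2008).

[Bar] T. Barbot, *Flots d'Anosov sur les variétés graphées au sens de Waldhausen*, Ann. Inst. Fourier 46 (1996).

[BM] T. Barthelmé and K. Mann, *Pseudo-Anosov flows: a plane approach*, arXiv:2509.15375.

[Bo] J. Bowden, *Approximating $C^0$-foliations by contact structures*, Geom. Funct. Anal. 26 (2016).

[CD] D. Calegari and N. Dunfield, *Laminations and groups of homeomorphisms of the circle*, Invent. Math. 152 (2003).

[CL] D. Calegari and I. Loukidou, *CaTherine wheels*, arXiv:2604.24619.

[CB] A. Casson and S. Bleiler, *Automorphisms of surfaces after Nielsen and Thurston*, Cambridge Univ. Press, 1988.

[CJR] M. Culler, W. Jaco and H. Rubinstein, *Incompressible surfaces in once-punctured torus bundles*, Proc. London Math. Soc. 45 (1982).

[Fe1] S. Fenley, *Foliations with good geometry*, J. Amer. Math. Soc. 12 (1999).

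[Fe2] S. Fenley, *Laminar free hyperbolic 3-manifolds*, Comment. Math. Helv. 82 (2007).

[FM] S. Fenley and L. Mosher, *Quasigeodesic flows in hyperbolic 3-manifolds*, Topology 40 (2001).

[FH] W. Floyd and A. Hatcher, *Incompressible surfaces in punctured-torus bundles*, Topology Appl. 13 (1982).

[FL] S. Frankel and M. Landry, *From quasigeodesic to pseudo-Anosov flows*, arXiv:2510.02217.

[Fr] D. Fried, *Transitive Anosov flows and pseudo-Anosov maps*, Topology 22 (1983).

[GO] D. Gabai and U. Oertel, *Essential laminations in 3-manifolds*, Ann. of Math. 130 (1989).

[Gh] É. Ghys, *Flots d'Anosov sur les 3-variétés fibrées en cercles*, Ergodic Theory Dynam. Systems 4 (1984).

[HKM] H. Helling, A. C. Kim and J. Mennicke, *A geometric study of Fibonacci groups*, J. Lie Theory 8 (1998).

[KR] W. Kazez and R. Roberts, *$C^0$ approximations of foliations*, Geom. Topol. 21 (2017).

[Mo1] L. Mosher, *Dynamical systems and the homology norm of a 3-manifold I*, Duke Math. J. 65 (1992).

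[Mo2] L. Mosher, *Laminations and flows transverse to finite depth foliations*, preprint, 1996.

[OS1] P. Ozsváth and Z. Szabó, *Holomorphic disks and genus bounds*, Geom. Topol. 8 (2004).

[OS2] P. Ozsváth and Z. Szabó, *On knot Floer homology and lens space surgeries*, Topology 44 (2005).

[RSS] R. Roberts, J. Shareshian and M. Stein, *Infinitely many hyperbolic 3-manifolds which contain no Reebless foliation*, J. Amer. Math. Soc. 16 (2003).

[Se] H. Segerman, *Detection of incompressible surfaces in hyperbolic punctured torus bundles*, arXiv:math/0610302.

[Ts] C. C. Tsang, *Veering branched surfaces, surgeries, and geodesic flows*, New York J. Math. 29 (2023).

[Yu] B. Yu, *Anosov flows on Dehn surgeries on the figure-eight knot*, arXiv:2103.16348.
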